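\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\BX}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\I}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Uniform compound Poisson approximation\\ for dependent rare events}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chen-Stein method approximates a count of dependent rare events by a Poisson random variable, with an error that does not grow with the mean. We prove that, in the Kolmogorov distance, the same is true when the events carry arbitrary real weights. If a point process can be coupled with its Palm versions up to a local error $\eps$, then each of its linear statistics is within $C\eps$ of the corresponding compound Poisson law, where $C$ is an absolute constant. No moment, lattice, aperiodicity or monotonicity condition is imposed on the weights. The case of independent events is a theorem of Zaitsev. We deduce that a sum of locally dependent non-negative variables, each non-zero with probability at most $p$, is within $O(p)$ of the compound Poisson law given by its clumps. The order is optimal. Applications concern $U$-statistics, determinantal processes and the Boolean model, and include the exact rate of convergence for the maximal inradius of a Poisson-Voronoi tessellation.
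\end{abstract}

\section{Introduction and main results}

For a finite measure $\nu$ on $\R$, let $P_\nu$ be the sum of the points of a Poisson process with intensity measure $\nu$. This compound Poisson variable is the natural approximation to a sum $S$ of many weakly dependent terms, each of which vanishes with high probability. We bound the Kolmogorov distance
$$
d_K(S,P_\nu)=\sup_{u\in\R}|\BP(S\le u)-\BP(P_\nu\le u)|
$$
uniformly in the expected number $\lambda$ of non-zero terms and in the values that these terms take.

For example, consider a stationary Poisson process of intensity $t$ in $\R^d$ and join two points if their distance is at most $\delta$. Give the edge $\{x,y\}$ a real weight $g(x,y)$, and let $S$ be the total weight of the edges with midpoint in a bounded set $W$. If $\nu$ is the intensity measure of these weights and $k_d$ is the volume of the unit ball, then Theorem \ref{thm:U} gives
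\begin{equation}\label{eq:example}
d_K(S,P_\nu)\le C\,tk_d\delta^d
\end{equation}
with an absolute constant $C$. This holds for all $W$ and $g$, whether $S$ is close to a Poisson, a stable or a normal law, or to none of them. For $g=1$ it follows from the Chen-Stein method, because the solution of the Poisson Stein equation contributes a so-called magic factor $1/\lambda$. Such factors are the basis of the uniform bounds of Pianoforte and Schulte \cite{PS} in stochastic geometry. For general weights no magic factor was available, and the bound of \cite[Section 7]{DST} exceeds \eqref{eq:example} by a factor of order $\lambda$.

We now state the general result. Let $\xi$ be a point process on a Borel space $\BX$ with finite intensity measure $\mu$, and write $\xi(f)=\int f\,d\xi$. Suppose that point processes $\xi^x$, depending measurably on $x\in\BX$, are defined on the same probability space as $\xi$ and satisfy
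$$
\BE\sum_{x\in\xi}F(x,\xi-\delta_x)=\int\BE F(x,\xi^x)\,\mu(dx)
$$
for all measurable $F\ge0$. Thus $\xi^x$ is a reduced Palm version of $\xi$, the analogue for point processes of a size-bias coupling. The error of the coupling is the measure
$$
\Gamma(dx,dy)=\mu(dx)\,\BE|\xi^x-\xi|(dy)
$$
on $\BX^2$, where $|\xi^x-\xi|$ counts the points in which the two processes differ.

\begin{theorem}\label{thm:main}
Assume that for some $\eps>0$,
\begin{equation}\label{eq:hyp}
\Gamma(B\times\BX)\le\eps\mu(B)\quad\text{and}\quad\Gamma(\BX\times B)\le\eps\mu(B)
\end{equation}
for all measurable $B\subset\BX$. Let $\eta$ be a Poisson process with intensity measure $\mu$. Then for every measurable $f:\BX\to\R$,
$$
d_K\big(\xi(f),\eta(f)\big)\le C\eps,
$$
where $C$ is an absolute constant.
\end{theorem}

Here $\eta(f)$ is distributed as $P_\nu$ with $\nu=\mu\circ f^{-1}$. If $f$ is an indicator function, the theorem is the classical Chen-Stein bound \cite{BHJ}. For general $f$, Poisson process approximation in total variation \cite{BB} gives the bound $\Gamma(\BX^2)\le\eps\mu(\BX)$, which is of no use once $\mu(\BX)\ge1/\eps$. Under local dependence, Theorem \ref{thm:main} takes the following form.

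\begin{corollary}\label{cor:local}
Let $(X_i)_{i\in I}$ be finitely many real random variables. Let $N_i\subset I$ satisfy $i\in N_i$, and $j\in N_i$ if and only if $i\in N_j$. Assume for each $i$ that $X_i$ is independent of $(X_j)_{j\notin N_i}$ and that
$$
\sum_{j\in N_i}\BP(X_j\ne0)+\sum_{j\in N_i\setminus\{i\}}\BP(X_j\ne0\mid X_i)\le\eps
\quad\text{a.s.\ on }\{X_i\neq0\}.
$$
Then $d_K(\sum_iX_i,P_\nu)\le C\eps$, where $\nu=\sum_i\BP(X_i\in\cdot\,,X_i\ne0)$.
\end{corollary}

The two sums are local versions of $b_1/\lambda$ and $b_2/\lambda$ in the notation of \cite{AGG}. For independent summands the bound is $C\max_i\BP(X_i\ne0)$. This is Zaitsev's theorem \cite{Zaitsev}, one of the sharp results in the theory of uniform limit theorems initiated by Kolmogorov; see \cite{AZ}.

For dependent summands, Stein's method for compound Poisson approximation was introduced by Barbour, Chen and Loh \cite{BCL}. Its main difficulty is that the solutions of the Stein equation can be exponentially large in $\lambda$ \cite{BU98}. Magic factors are known for special measures $\nu$ on $\N$, for instance if $k\nu(\{k\})$ is decreasing \cite{BCL,BX00} or if $\nu$ is mostly concentrated at $1$ \cite{BX99}; further sufficient conditions are given in \cite{Daly}. Barbour and Utev \cite{BU99} obtained the right order for aperiodic jump distributions with an exponential moment, with constants that depend on the jump distribution and with an additional error term. See \cite{BC,CN} for surveys. We know of no earlier bound for general dependent summands that is uniform in both $\lambda$ and the jump distribution.

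Corollary \ref{cor:local} requires that non-zero terms seldom occur together. The next theorem allows them to form clumps, as in Aldous's heuristic \cite{Aldous}. A graph on $I$ is a dependency graph for $(X_i)_{i\in I}$ if $(X_i)_{i\in A}$ and $(X_i)_{i\in B}$ are independent whenever $A$ and $B$ are disjoint and not joined by an edge. Call $i$ \emph{active} if $X_i\ne0$. Call a non-empty set $A\subset I$ \emph{linked} if any two of its elements are joined by a chain in $A$ whose steps have graph distance at most $4$. The \emph{clumps} are the maximal linked sets of active vertices. We put $S_A=\sum_{i\in A}X_i$, $S=S_I$ and
\begin{equation}\label{eq:clump}
\nu(B)=\BE\,\#\{\text{clumps }A: S_A\in B\setminus\{0\}\}.
\end{equation}

\begin{theorem}\label{thm:clump}
Let $(X_i)_{i\in I}$ be finitely many non-negative random variables with a dependency graph whose degrees are less than $D$. If $\BP(X_i\ne0)\le p$ for all $i$, then with $\nu$ as in \eqref{eq:clump},
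$$
d_K(S,P_\nu)\le C_D\,p,
$$
where $C_D$ depends only on $D$.
\end{theorem}

For an $m$-dependent field on $\Z^d$ one first groups the summands into cubes of side $m$, and obtains the bound $C_dm^dp$. If the summands are local functions of independent variables, as is usual in stochastic geometry, they may have both signs.

\begin{theorem}\label{thm:signed}
Let $Y_1,\dots,Y_n$ be independent random elements, and for $i$ in a finite set $I$ let $X_i$ be a real measurable function of $(Y_j)_{j\in J_i}$. Assume that $|J_i|\le D$, that each $j$ lies in at most $D$ of the sets $J_i$, and that $\BP(X_i\ne0)\le p$. Then there is a finite measure $\nu$ with $d_K(\sum_iX_i,P_\nu)\le C_D\,p$.
\end{theorem}

We have not tried to optimize the constants or their dependence on $D$. The following examples explain the form of the results.

\begin{remark}\rm
Let $B_i$, $i\in\Z/n\Z$, be independent Bernoulli variables with mean $p$.
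\begin{itemize}
\item[(i)] The order of all the bounds is optimal. For $X_i=B_i$ and $p=1/n$, the error at $u=0$ in Corollary \ref{cor:local} is $e^{-1}-(1-p)^n$, which is of order $p$. For $n=1$ the same is true only with $p^2$, so it is the case of many summands that matters. There no other choice of $\nu$ helps if the mean and the integer values are to be kept: such a $P_\nu$ has variance at least $np$, while $S$ has variance $np(1-p)$.
\item[(ii)] The Kolmogorov distance cannot be replaced by the total variation distance in Theorem \ref{thm:main}. If $X_i=c_iB_i$ with $c_i$ linearly independent over $\mathbb Q$, the value of $P_\nu$ reveals whether some $c_i$ occurs twice. So the total variation distance tends to $1$ as $n\to\infty$.
\item[(iii)] In Theorem \ref{thm:clump} one cannot use the measure customary in Stein's method,
$$
\tilde\nu(dy)=y^{-1}\sum_i\BE\Big[X_i\I\Big\{\sum_{|j-i|\le k}X_j\in dy\Big\}\Big],\qquad k\ge1\text{ fixed}.
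$$
Take $X_i=B_i+B_{i+1}$ and $n=\lfloor p^{-2}\rfloor$. Then $S$ is even, while $\tilde\nu$ gives mass of order $np^2\approx1$ to the odd integers. Since $P_{\tilde\nu}$ has variance of order $1/p$, it has an odd atom of mass at least $c\sqrt p$.
\item[(iv)] For signed summands, \eqref{eq:clump} can be the wrong measure. If $X_i=B_i-B_{i+1}$, then $S=0$, but an isolated run of five ones gives two clumps with sums $-1$ and $1$. In the proof of Theorem \ref{thm:signed} we therefore rearrange the sum before forming clumps.
\end{itemize}
\end{remark}

The proof of Theorem \ref{thm:main} replaces the points of $\xi$ by Poisson points in stages, beginning with those where $|f|$ is largest and doubling their expected number at each stage. At each stage the test function is split into two parts. The first is smooth on the scale of the remaining weights. We treat it by perturbing the \emph{normal} Stein equation within a class of band-limited functions; the perturbation idea comes from \cite{BX99,BCX}. The second part is localized on that scale, and we prove a magic factor for it that is summable over the stages. This step uses two ideas of Arak \cite{Arak,AZ}. A concentrated compound Poisson law has most of its jumps near a generalized arithmetic progression of small rank, and on such a progression a step function agrees with a function whose Fourier transform is small in $L^1$. We prove the versions that we need.

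Section \ref{sec:proofs} contains the proofs of the results above. In Section \ref{sec:appl} we apply them to Poisson $U$-statistics with real kernels, to determinantal processes, to the Boolean model and to the maximal inradius of a Poisson-Voronoi tessellation.

\section{Proof of the main results}\label{sec:proofs}

Throughout, $C$ denotes absolute constants and $\|\cdot\|$ the supremum norm on $\R$. We write $\Delta_aH(z)=H(z+a)-H(z)$. For a finite measure $\nu$ on $\R$ and $r>0$ put
$$
\psi_\nu(t)=\int(1-\cos ta)\,\nu(da),\qquad
q_\nu(r)=\frac1\pi\int_\R\frac{r\,e^{-\psi_\nu(t)}}{1+r^2t^2}\,dt,\qquad
\varphi_r(a)=1\wedge\frac{a^2}{r^2}.
$$
Note that $|\BE e^{itP_\nu}|=e^{-\psi_\nu(t)}$. For a finite set $U\subset\R$ and $m\in\N$ let
$$
[U]_m=\Big\{\sum_{u\in U}n_uu:\ n_u\in\Z,\ |n_u|\le m\Big\},\qquad[\emptyset]_m=\{0\}.
$$
Parts a) and b) of the first lemma are classical concentration inequalities, and c) is a version of Arak's inverse theorem; see \cite[Chapter II]{AZ}.

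\begin{lemma}\label{lem:conc}
Let $\nu$ be a finite measure on $\R$ and $r>0$.
\begin{itemize}
\item[a)] If $|\BE e^{itY}|\le e^{-\psi_\nu(t)}$ for all $t$, then $\sup_z\BE(1+|z+Y|/r)^{-2}\le Cq_\nu(r)$.
\item[b)] $q_\nu(r)\le C(\int\varphi_r\,d\nu)^{-1/2}$.
\item[c)] Let $M\in\N$. If $\nu\big(\R\setminus([U]_1+[-r,r])\big)\ge M$ for all $U$ with $|U|\le M$, then $q_\nu(r)\le C\cdot0.7^M$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) follows from $(1+y^2/r^2)^{-1}=\frac r2\int e^{-r|t|}e^{ity}\,dt$.

Let $Z$ be a standard Cauchy variable, so that $q_\nu(r)=\BE e^{-\psi_\nu(Z/r)}$, and let $L=\int\varphi_r\,d\nu>0$. Jensen's inequality for the probability measure $\varphi_r\,d\nu/L$ gives
$$
q_\nu(r)\le\sup_{b>0}\BE\exp\Big(-\frac{L(1-\cos bZ)}{(1\wedge b)^2}\Big).
$$
The density of $bZ$ modulo $2\pi$ is a Poisson kernel, bounded by $C/(1\wedge b)$. Together with $1-\cos\theta\ge2\theta^2/\pi^2$ on $[-\pi,\pi]$, this proves b).

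For c), let $Y$ be the sum of the points of a Poisson process with intensity measure $\nu$, each multiplied by an independent uniform sign. Then $\BE e^{itY}=e^{-\psi_\nu(t)}$, and hence $q_\nu(r)=\BE e^{-|Y|/r}$. Write the process as the union of $M$ independent Poisson processes with intensity measure $\nu/M$ and inspect them in turn, starting with $U=\emptyset$. If the current process has a point outside $[U]_1+[-r,r]$, add one such point to $U$. Each step succeeds with conditional probability at least $1-e^{-1}$, so the final set satisfies
$$
\BE2^{-|U|}\le\big((1+e^{-1})/2\big)^M\le0.7^M.
$$
Two different sums $\sum_{u\in U}\pm u$ differ by more than $2r$, as one sees from the last added point at which their signs differ. Averaging over the signs of the points of $U$, with everything else fixed, therefore gives $\BE e^{-|Y|/r}\le C\,\BE2^{-|U|}$.
\end{proof}

Call $h:\R\to\R$ \emph{$\tau$-localized} if it is right-continuous, twice continuously differentiable on $\R\setminus\{0\}$, and
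$$
|h^{(i)}(z)|\le|z|^{-i}(1+|z|/\tau)^{-2},\qquad z\ne0,\quad i=0,1,2.
$$
Such a function may jump at $0$. The next lemma provides the magic factor for these functions. The trivial bound for its left-hand side is of order $n\|H\|$, and the lemma gains a factor of almost $1/n$ over the estimate that follows from this.

\begin{lemma}\label{lem:magic}
Let $n\ge1$ and $\tau>0$, and let $\nu$ satisfy $\nu(\R)\le4n$ and $\nu(\{a:|a|\ge\tau\})\ge n$. Let $h$ be $\tau$-localized and $H(z)=\BE h(z+P_\nu)$. Then $\|H\|\le Cn^{-1/2}$, and for every measure $\gamma$ on $\R^2$ whose two marginals are at most $\nu$,
\begin{equation}\label{eq:magic}
\int\|\Delta_a\Delta_bH\|\,\gamma(da,db)\le Cn^{-1/2}\log^2(2n).
\end{equation}
\end{lemma}

\begin{proof}
By scaling we take $\tau=1$. Lemma \ref{lem:conc} a) and b) give
\begin{equation}\label{eq:supH}
\sup_z\BE|h(z+P_\nu)|\le Cn^{-1/2},
\end{equation}
which proves the first claim, and also \eqref{eq:magic} for bounded $n$. Put $M=\lceil6\log n\rceil$ and $m=\lceil n^3\rceil+2$. We may assume that $1\le M\le n/2$.

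Fix a smooth even function $\chi$, non-increasing on $[0,\infty)$, that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $\rho>0$ let $h_\rho(z)=h(z)(1-\chi(z/\rho))$ and $H_\rho(z)=\BE h_\rho(z+P_\nu)$. Then
\begin{equation}\label{eq:hrho}
\|h_\rho^{(i)}\|\le C\rho^{-i}(1+\rho)^{-2},\qquad i=0,1,2.
\end{equation}

\emph{Step 1: reduction to a structured scale.}
Call $r>0$ structured if there is a set $U$ with $|U|\le M$ such that $B=[U]_1+[-r,r]$ satisfies $\nu(\R\setminus B)\le M$. All large $r$ are structured, and the property is preserved when $r$ increases. Let $r_0$ be the infimum of the structured values. We claim that it suffices to prove \eqref{eq:magic} with $H_r$ in place of $H$ for every structured $r$.

If $r_0>0$, take $r=2r_0$. Since $r_0/2$ is not structured, Lemma \ref{lem:conc} a) and c) give
$$
\|H-H_r\|\le\sup_z\BP(|z+P_\nu|\le4r_0)\le Cq_\nu(r_0/2)\le Cn^{-2},
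$$
and the claim follows from $\gamma(\R^2)\le4n$. If $r_0=0$, let $r\to0$. Then $H_r\to H$ outside a countable set. As $H$ is right-continuous, $\|\Delta_a\Delta_bH\|\le\liminf\|\Delta_a\Delta_bH_r\|$, and Fatou's lemma applies.

From now on we fix a structured $r$ and the corresponding sets $U$ and $B$.

\emph{Step 2: a progression contains few scales.}
The compact set $G=[U]_m+[-mr,mr]$ contains all sums of at most $m$ elements of $B$. Let $\cK$ consist of $0$ and of those $k\in\N$ for which some $y\in G-G$ satisfies $2^{k-1}r\le|y|\le2^{k+1}r$. We show that
\begin{equation}\label{eq:scales}
|\cK|\le C\log^2n.
\end{equation}
There are at most $C\log n$ values of $k$ with $2^k<8m$. For every other $k\in\cK$ there is $v_k\in[U]_{2m}$ with $2^{k-2}r\le|v_k|\le2^{k+2}r$. Suppose that $N$ of these $k$ lie in one residue class modulo $5$. Then each $|v_k|$ is at least twice the preceding one, so the $2^N$ subset sums of these $v_k$ are distinct. They belong to $[U]_{2mN}$, whence $2^N\le(4mN+1)^M$. This gives $N\le CM\log(mM)$ and proves \eqref{eq:scales}.

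\emph{Step 3: decomposition of the test function on $G$.}
Let $\chi_0(y)=\chi(y/r)$ and $\chi_k(y)=\chi(2^{-k}y/r)-\chi(2^{1-k}y/r)$ for $k\ge1$. These functions are non-negative and sum to $1$. Put $\rho_k=r\max\{1,2^{k-3}\}$. Fix $z\in\R$, let $y_0$ be a point of $G$ closest to $-z$, and define
$$
g_k(y)=h_{\rho_k}(z+y)\,\chi_k(y-y_0),\qquad y\in\R.
$$
Every $y\in G$ satisfies $|y-y_0|\le2|z+y|$. If moreover $\chi_k(y-y_0)\ne0$ with $k\ge4$, then $|z+y|\ge2^{k-2}r=2\rho_k$, and so $h_{\rho_k}(z+y)=h_r(z+y)$. For $k\le3$ we have $\rho_k=r$. Therefore
\begin{equation}\label{eq:decomp}
h_r(z+y)=\sum_{k\in\cK}g_k(y)\qquad\text{for all }y\in G.
\end{equation}
We have $\sum_k|g_k|\le1$ on $\R$. The function $g_k$ is supported in an interval of length $32\rho_k$ and satisfies the bounds \eqref{eq:hrho} with $\rho=\rho_k$. Two integrations by parts show that its Fourier transform satisfies
\begin{equation}\label{eq:ghat}
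|\hat g_k(t)|\le\frac{C}{(1+\rho_k)^2}\cdot\frac{\rho_k}{1+\rho_k^2t^2}.
\end{equation}
Neither this bound nor the set $\cK$ depends on $z$.

\emph{Step 4: conclusion.}
Let $\nu'$ be the restriction of $\nu$ to $B$, and let $a,b\in B$. By Markov's inequality, $P_{\nu'}$ has at most $m-2$ summands with probability at least $1-4n^{-2}$. In that case $P_{\nu'}+\{0,a,b,a+b\}\subset G$. So \eqref{eq:decomp}, \eqref{eq:ghat} and Fourier inversion give
$$
|\BE\Delta_a\Delta_bh_r(z+P_{\nu'})|\le\frac C{n^2}+\sum_{k\in\cK}\frac{C}{(1+\rho_k)^2}\int|e^{ita}-1|\,|e^{itb}-1|\,\frac{\rho_k\,e^{-\psi_{\nu'}(t)}}{1+\rho_k^2t^2}\,dt.
$$
The right-hand side does not depend on $z$. It also bounds $\|\Delta_a\Delta_bH_r\|$, because $P_\nu$ is the sum of $P_{\nu'}$ and an independent variable. By the Cauchy-Schwarz inequality and the assumption on $\gamma$,
$$
\int_{B^2}|e^{ita}-1|\,|e^{itb}-1|\,\gamma(da,db)\le2\psi_{\nu'}(t).
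$$
Using $xe^{-x}\le e^{-x/2}$, we obtain
$$
\int_{B^2}\|\Delta_a\Delta_bH_r\|\,d\gamma\le\frac Cn+C\sum_{k\in\cK}\frac{q_{\nu'/2}(\rho_k)}{(1+\rho_k)^2}.
$$
Since $\nu'(\{|a|\ge1\})\ge n-M\ge n/2$, Lemma \ref{lem:conc} b) yields $q_{\nu'/2}(\rho)\le C(1+\rho)n^{-1/2}$. By \eqref{eq:scales}, the integral over $B^2$ is at most $Cn^{-1/2}\log^2n$. Finally, $\gamma(\R^2\setminus B^2)\le2M$, so by \eqref{eq:supH} the remaining integral is at most $CMn^{-1/2}$.
\end{proof}

We turn to smooth test functions. For $b>0$ let $\cB_b$ be the class of real functions $H$ on $\R$ that extend to entire functions with $\sup_z|H(z)|e^{-b|\operatorname{Im}z|}<\infty$. This class is closed under differentiation and under convolution with finite measures. Bernstein's inequality states that $\|H'\|\le b\|H\|$ for $H\in\cB_b$; see \cite[Chapter 11]{Boas}.

\begin{lemma}\label{lem:smooth}
In the setting of Theorem \ref{thm:main}, let $|f|\le\tau$ hold $\mu$-almost everywhere. Then for all $H\in\cB_{1/(4\tau)}$,
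$$
|\BE H(\xi(f))-\BE H(\eta(f))|\le8\eps\|H\|.
$$
\end{lemma}

\begin{proof}
Let $b=1/(4\tau)$ and $\sigma^2=\int f^2d\mu$, which we may assume to be positive. Put $V=\xi(f)-\mu(f)$ and $V^*=\eta(f)-\mu(f)$, and let
$$
\delta=\sup\{|\BE H(V)-\BE H(V^*)|:\ H\in\cB_b,\ \|H\|\le1\}\le2.
$$
We have to show that $\delta\le8\eps$. Fix $H\in\cB_b$ with $\|H\|\le1$, and let $N$ be standard normal. The bounded solution of the normal Stein equation $\sigma^2g'(z)-zg(z)=H(z)-\BE H(\sigma N)$ is
$$
g(z)=-\int_0^1\BE H'\big(sz+\sqrt{1-s^2}\,\sigma N\big)\,ds,
$$
and it satisfies $\sigma^2\|g'\|\le2\|H-\BE H(\sigma N)\|\le4$; see \cite[Lemma 2.5]{Ross} for this bound. The formula shows that $g\in\cB_b$. Hence the function
$$
\tilde H(z)=\int f(x)\big[g(z+f(x))-g(z)-f(x)g'(z)\big]\,\mu(dx)
$$
belongs to $\cB_b$. By Taylor's formula and Bernstein's inequality,
$$
\|\tilde H\|\le\tfrac12\tau\sigma^2\|g''\|\le\tfrac12\tau b\,\sigma^2\|g'\|\le\tfrac12.
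$$
With $V^x=\xi^x(f)-\mu(f)$, the definition of the Palm versions gives
$$
\BE[Vg(V)]=\int f(x)\,\BE\big[g(V^x+f(x))-g(V)\big]\,\mu(dx)=\BE\big[\sigma^2g'(V)+\tilde H(V)\big]+R,
$$
where $R$ is the error made in replacing $V^x$ by $V$. By the Cauchy-Schwarz inequality and \eqref{eq:hyp},
$$
|R|\le\|g'\|\int|f(x)f(y)|\,\Gamma(dx,dy)\le\eps\sigma^2\|g'\|\le4\eps.
$$
Thus $\BE H(V)-\BE H(\sigma N)=-\BE\tilde H(V)-R$. By the Mecke formula the same identity holds for $V^*$ with $R=0$. Subtracting the two identities gives $\delta\le\delta/2+4\eps$.
\end{proof}

For measurable $w:\BX\to[0,1]$, let $w\circ\xi$ be obtained by keeping each point $x$ of $\xi$ independently with probability $w(x)$. This process has intensity measure $w\mu$ and reduced Palm versions $w\circ\xi^x$. If the common points of $\xi$ and $\xi^x$ are kept or deleted together, its coupling error is at most $w(x)w(y)\Gamma(dx,dy)$. So $w\circ\xi$ satisfies \eqref{eq:hyp} with the same $\eps$.

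Let $\eta_w$ be a Poisson process with intensity measure $w\mu$, independent of everything else, and put
$$
S_w=\big((1-w)\circ\xi\big)(f)+\eta_w(f).
$$
The choices $w=0$ and $w=1$ give the two variables in Theorem \ref{thm:main}. The next lemma is a form of the generator approach of \cite{Barbour}.

\begin{lemma}\label{lem:interp}
Let $0\le w\le w'\le1$, and let $h$ be bounded and right-continuous. Put $w^s=(1-s)w+sw'$ and $H_s(z)=\BE h(z+\eta_{w^s}(f))$. Then
$$
|\BE h(S_w)-\BE h(S_{w'})|\le\int_0^1\int w'(x)\,\|\Delta_{f(x)}\Delta_{f(y)}H_s\|\,\Gamma(dx,dy)\,ds.
$$
\end{lemma}

\begin{proof}
For a finite configuration $\omega$ let $F_{s,x}(\omega)=\BE\,\Delta_{f(x)}H_s\big(((1-w^s)\circ\omega)(f)\big)$. We differentiate with respect to the Poisson intensity (see \cite[Chapter 19]{LP}) and with respect to the retention probabilities. This is justified because $h$ is bounded and $\mu$ is finite, and it gives
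\begin{align*}
\frac d{ds}\BE h(S_{w^s})
&=\int(w'-w)(x)\,\BE F_{s,x}(\xi)\,\mu(dx)-\BE\sum_{x\in\xi}(w'-w)(x)F_{s,x}(\xi-\delta_x)\\
&=\int(w'-w)(x)\,\BE\big[F_{s,x}(\xi)-F_{s,x}(\xi^x)\big]\,\mu(dx).
\end{align*}
Adding or removing a point $y$ changes $F_{s,x}$ by at most $\|\Delta_{f(x)}\Delta_{f(y)}H_s\|$. Passing from $\xi$ to $\xi^x$ one point at a time proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By restricting to $\{f\ne0\}$, which is a thinning, we may assume that $f$ has no zeros. Let $J$ be the least non-negative integer with $2^J\ge\mu(\BX)$. For $0\le j<J$ put
$$
\tau_j=\sup\{\tau:\mu(|f|\ge\tau)\ge2^j\}\in(0,\infty),\qquad
\theta_j=\I\{|f|>\tau_j\}+c_j\I\{|f|=\tau_j\},
$$
where $c_j\in[0,1]$ is chosen so that $\mu(\theta_j)=2^j$. Let $\theta_J=1$. The numbers $\tau_j$ are non-increasing, and the functions $\theta_j$ are non-decreasing in $j$. Here and below, relations between functions on $\BX$ hold $\mu$-almost everywhere, which suffices by \eqref{eq:hyp}.

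In order to use Lemma \ref{lem:magic}, we enlarge $\theta_j$ so that it also covers the points affected by the coupling. For bounded $w\ge0$ let $Pw$ be the density with respect to $\mu$ of the second marginal of $\eps^{-1}w(x)\Gamma(dx,dy)$. By \eqref{eq:hyp}, $P1\le1$ and $\mu(Pw)\le\mu(w)$. Define
$$
w_j=1\wedge\sum_{k=0}^\infty2^{-k}P^k\theta_j,\qquad0\le j\le J.
$$
Applying $P$ to the series gives at most twice the series. Hence
\begin{equation}\label{eq:w}
w_0\le\dots\le w_J=1,\qquad w_j\ge\theta_j,\qquad\mu(w_j)\le2^{j+1},\qquad Pw_j\le2w_j.
\end{equation}
Lemma \ref{lem:interp} with $w=0$ and $w'=w_0$ gives $d_K(\xi(f),S_{w_0})\le8\eps$. If $J=0$ we are done, so let $J\ge1$.

Let $F$ be the distribution function of a fixed Schwartz density whose Fourier transform is supported in $[-1/4,1/4]$. Then $F\in\cB_{1/4}$. For $j<J$ put
$$
F_j(z)=F(z/\tau_j),\qquad h_j=\I_{[0,\infty)}-F_j.
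$$
We have $F_j\in\cB_{1/(4\tau_j)}$, and $h_j$ is an absolute constant times a $\tau_j$-localized function. Fix $u\in\R$ and write $e_j(h)=\BE h(S_{w_j}-u)-\BE h(\eta(f)-u)$. Since $e_J=0$,
\begin{equation}\label{eq:telescope}
e_0(\I_{[0,\infty)})=e_0(F_0)+\sum_{j=1}^{J-1}e_j(h_{j-1}-h_j)+\sum_{j=0}^{J-1}\big[e_j(h_j)-e_{j+1}(h_j)\big].
\end{equation}

We first bound the smooth terms. The process $(1-w_j)\circ\xi$ has no points with $|f|>\tau_j$, and $\eta$ is the sum of $\eta_{w_j}$ and an independent Poisson process with intensity measure $(1-w_j)\mu$. Lemma \ref{lem:smooth}, applied to $(1-w_j)\circ\xi$, therefore gives
$$
|e_j(g)|\le8\eps\sup_z|\BE g(z+\eta_{w_j}(f))|,\qquad g\in\cB_{1/(4\tau_j)}.
$$
In particular $|e_0(F_0)|\le8\eps$. For $j\ge1$ the function $g=h_{j-1}-h_j=F_j-F_{j-1}$ belongs to $\cB_{1/(4\tau_j)}$ and satisfies $|g(z)|\le C(1+|z|/\tau_{j-1})^{-2}$. The measure $w_j\mu$ gives mass at least $2^{j-1}$ to $\{|f|\ge\tau_{j-1}\}$. So Lemma \ref{lem:conc} a) and b) yield
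\begin{equation}\label{eq:typeII}
|e_j(h_{j-1}-h_j)|\le C\eps2^{-j/2}.
\end{equation}

For the last sum in \eqref{eq:telescope} we use Lemma \ref{lem:interp} with $w=w_j$, $w'=w_{j+1}$ and $h=h_j(\cdot-u)$. Put $n=2^j$. Let $\nu_s$ be the image of $w^s\mu$ under $f$, and let $\gamma$ be the image of $w_{j+1}(x)\Gamma(dx,dy)$ under $(x,y)\mapsto(f(x),f(y))$. By \eqref{eq:w},
$$
\nu_s(\R)\le4n,\qquad\nu_s(\{|a|\ge\tau_j\})\ge n,\qquad\gamma(\R^2)\le4\eps n.
$$
The marginals of $w_{j+1}(x)\Gamma(dx,dy)$ are at most $\eps w_{j+1}\mu$ and $\eps(Pw_{j+1})\mu\le2\eps w_{j+1}\mu$. Since $sw_{j+1}\le w^s$, both marginals of $\gamma$ are at most $(2\eps/s)\nu_s$. The two bounds of Lemma \ref{lem:magic} now give
$$
\int\|\Delta_a\Delta_bH_s\|\,\gamma(da,db)\le C\eps n^{-1/2}\Big(n\wedge\frac{\log^2(2n)}s\Big).
$$
Integrating over $s\in(0,1)$, we obtain
\begin{equation}\label{eq:typeI}
|e_j(h_j)-e_{j+1}(h_j)|\le C\eps(j+1)^32^{-j/2}.
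\end{equation}
The bounds \eqref{eq:typeII} and \eqref{eq:typeI} are summable in $j$. Thus \eqref{eq:telescope} shows that $|\BP(S_{w_0}\ge u)-\BP(\eta(f)\ge u)|\le C\eps$ for all $u$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $\xi_i=\I\{X_i\ne0\}\delta_{(i,X_i)}$, $\xi=\sum_i\xi_i$ and $f(i,a)=a$. Conditioning on $X_i=a$ does not change the law of $(X_j)_{j\notin N_i}$. So for $x=(i,a)$ there is a vector that has the conditional law of $(X_j)_{j\in I}$ given $X_i=a$ and agrees with $(X_j)_{j\in I}$ outside $N_i$. Its non-zero coordinates with $j\ne i$ define a reduced Palm version $\xi^x$. For this coupling,
$$
\Gamma\le\sum_i\sum_{j\in N_i}\BE\xi_i\otimes\BE\xi_j+\sum_i\sum_{j\in N_i\setminus\{i\}}\BE[\xi_i\otimes\xi_j].
$$
The measure on the right is symmetric, and by assumption its first marginal is at most $\eps\mu$. Hence Theorem \ref{thm:main} applies.
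\end{proof}

Corollary \ref{cor:local} cannot be applied directly to clumps. The event that $A$ is a clump requires the surrounding vertices to be inactive, and this can make another clump nearby very likely. The proof of the next proposition shows that clumps with this property are rare enough to be neglected. Write $Q(Y,r)=\sup_u\BP(u<Y\le u+r)$ and $\varphi_0(a)=\I\{a\ne0\}$.

\begin{proposition}\label{prop:clump}
Let $(X_i)_{i\in I}$ be as in Theorem \ref{thm:clump}, but with real values, and let $\nu$ be given by \eqref{eq:clump}. Put $\Lambda(r)=\sum_i\BE\varphi_r(X_i)$. Then for all $r\ge0$,
$$
d_K(S,P_\nu)\le C_D\big(p+p^3\Lambda(r)\big)+Q(S,2r)\wedge Q(P_\nu,2r).
$$
\end{proposition}

\begin{proof}
We may assume that $p$ is small in terms of $D$. A ball of radius $k$ in the graph has at most $D^k$ vertices. For an active vertex $i$ let $A(i)$ be its clump. At most $(eD^4)^s$ linked sets of size $s$ contain $i$. Each of them contains at least $s/D$ pairwise non-adjacent vertices, one of which is $i$. Hence on $\{X_i\ne0\}$,
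\begin{equation}\label{eq:size}
\BP(|A(i)|\ge s\mid X_i)\le(eD^4)^sp^{s/D-1}.
\end{equation}

\emph{Good and bad clumps.}
Call a linked set $A$ small if $|A|<4D$. For such a set let $X_A=(X_i)_{i\in A}$, let $E_k$ be the event that no vertex at distance $1,\dots,k$ from $A$ is active, and put $a_k=\BP(E_k\mid X_A)$, so that $a_0=1$. A clump is \emph{good} if it is small and $a_4\ge a_3/2$, and \emph{bad} otherwise.

Let $\beta=4D^5p\le1/4$ and $k\in\{2,3,4\}$. The variables at distance $k$ from $A$ are independent of those at distance at most $k-2$, and so
$$
a_{k-1}-a_k\le\beta a_{k-2}.
$$
Consequently, $a_k<a_{k-1}/2$ implies $a_{k-1}<2\beta a_{k-2}\le a_{k-2}/2$. Applying this for $k=4,3,2$, we see that $a_4<a_3/2$ implies $a_4\le(2\beta)^3$. Thus a small set $A$ is a bad clump with conditional probability at most $(2\beta)^3$ given $X_A$. The number of small sets containing $i$ is bounded in terms of $D$. Together with \eqref{eq:size} for $s\ge4D$, this gives on $\{X_i\neq0\}$
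$$
\BE\big[|A(i)|^2\,\I\{A(i)\text{ is bad}\}\bigm|X_i\big]\le C_Dp^3.
$$
Since $\varphi_r(S_A)\le|A|\sum_{i\in A}\varphi_r(X_i)$, it follows that
\begin{equation}\label{eq:bad}
\BE\sum_{\text{bad clumps }A}|A|\,\varphi_r(S_A)\le C_Dp^3\Lambda(r).
\end{equation}
Split $S=S'+S''$ and $\nu=\nu'+\nu''$ into the contributions of the good and the bad clumps.

\emph{The good clumps.}
For small $A$ let $Z_A=S_A\I\{A\text{ is a good clump}\}$, and let $N_A$ consist of the small sets at distance at most $9$ from $A$. The variable $Z_A$ is determined by the $X_j$ within distance $4$ of $A$, so it is independent of $(Z_{A'})_{A'\notin N_A}$. Clumps are disjoint, and therefore
$$
\sum_{A'\in N_A}\BP(Z_{A'}\ne0)\le|A|D^9p.
$$
For a Borel set $B\not\ni0$ we have $\{Z_A\in B\}=E\cap E_4$, where $E$ is determined by $X_A$ and $a_3\le2a_4$ on $E$. If $j$ has distance at least $5$ from $A$, then $X_j$ is independent of $E\cap E_3$, whence
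$$
\BP(Z_A\in B,\,X_j\ne0)\le p\,\BP(E\cap E_3)\le2p\,\BP(Z_A\in B).
$$
If $A$ is a clump, every other clump in $N_A$ contains a vertex whose distance from $A$ lies between $5$ and $9$. So Corollary \ref{cor:local} applies to $(Z_A)$ with $\eps=12D^{10}p$, and
\begin{equation}\label{eq:good}
d_K(S',P_{\nu'})\le C_Dp.
\end{equation}

\emph{The bad clumps.}
For linked $A$ let $V_A=S_A\I\{A\text{ is a bad clump},|S_A|\le r\}$, and let $c=\sum_A\BE V_A$. The variables $V_A$ and $V_{A'}$ are independent if $A$ and $A'$ have distance at least $10$. In any configuration, at most $D^9|A|$ clumps lie within distance $9$ of a given set $A$. With an independent copy $(\tilde V_A)$ and the inequality $2|xy|\le x^2+y^2$ we get
$$
\operatorname{Var}\Big(\sum_AV_A\Big)\le\sum_{\operatorname{dist}(A,A')\le9}\BE\big[|V_AV_{A'}|+|V_A\tilde V_{A'}|\big]\le2D^9\,\BE\sum_A|A|V_A^2.
$$
By \eqref{eq:bad}, this is at most $C_Dr^2p^3\Lambda(r)$, and the probability that some bad clump has $|S_A|>r$ is at most $C_Dp^3\Lambda(r)$. Chebyshev's inequality, which is not needed if $r=0$, gives
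$$
\BP(|S''-c|>r)\le C_Dp^3\Lambda(r).
$$
The same truncation gives $\BP(|P_{\nu''}-c|>r)\le\int\varphi_r\,d\nu''\le C_Dp^3\Lambda(r)$.

Combining these bounds with \eqref{eq:good}, we obtain for all $u\in\R$
$$
\BP(S\le u)\le\BP(P_\nu\le u+2r)+\delta,\qquad\BP(P_\nu\le u)\le\BP(S\le u+2r)+\delta,
$$
where $\delta=C_D(p+p^3\Lambda(r))$. These two inequalities imply the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clump}]
Let $p>0$ be small in terms of $D$. If $\Lambda(0)\le p^{-2}$, use Proposition \ref{prop:clump} with $r=0$. Otherwise, by continuity, there is $r>0$ with $\Lambda(r)=p^{-2}$. Since $S_A\ge X_i\ge0$ for $i\in A$, \eqref{eq:size} gives
$$
\int\varphi_r\,d\nu\ge\sum_i\BE\Big[\I\{X_i\ne0\}\frac{\varphi_r(X_i)}{|A(i)|}\Big]\ge\frac{\Lambda(r)}{8D}.
$$
Thus $Q(P_\nu,2r)\le C_Dp$ by Lemma \ref{lem:conc} a) and b), and Proposition \ref{prop:clump} gives the result.
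\end{proof}

For Theorem \ref{thm:signed} we use the following form of the Lov\'asz local lemma \cite[Theorem 1.1]{HSS}. Consider finitely many events determined by independent variables. Suppose that each has probability at most $1/(e(k+1))$ and shares variables with at most $k$ of the events. Then with positive probability none of them occurs. Moreover, conditioning on this increases by a factor of at most $e$ the expectation of any non-negative function that shares variables with at most $k$ of the events.

\begin{proof}[Proof of Theorem \ref{thm:signed}]
Again let $p>0$ be small in terms of $D$. Write $S=\sum_iX_i=g(Y)$, let $Y'$ be an independent copy of $Y=(Y_1,\dots,Y_n)$, and put
$$
Z_j=g(Y_1,\dots,Y_j,Y'_{j+1},\dots,Y'_n)-g(Y_1,\dots,Y_{j-1},Y'_j,\dots,Y'_n).
$$
Then $\sum_jZ_j=g(Y)-g(Y')$ and $\BP(Z_j\ne0)\le2Dp$. The variable $Z_j$ depends only on the coordinates in $N_j=\{j\}\cup\bigcup_{i:j\in J_i}J_i$. Each $N_j$ has at most $D^2$ elements and meets at most $D^4$ of the sets $N_k$. Let $\Lambda_*(r)=\sum_j\BE\varphi_r(Z_j)$. Take $r=0$ if $\Lambda_*(0)\le p^{-2}$, and otherwise choose $r>0$ with $\Lambda_*(r)=p^{-2}$.

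We first show that $Q(S,2r)\le C_Dp$, which is trivial for $r=0$. Let $r>0$. By greedy colouring there is a set $J$ such that the $N_j$, $j\in J$, are disjoint and $\sum_{j\in J}\BE\varphi_r(Z_j)\ge D^{-4}p^{-2}$. Given $(Y_k)_{k\notin J}$, the variable $S$ is a constant plus the sum of the independent variables $G_j=\sum_{i:j\in J_i}X_i$, $j\in J$. Their conditional characteristic functions $\phi_j(t)$ depend on disjoint sets of coordinates, and $\BE|\phi_j(t)|^2=\BE\cos tZ_j$. Hence
$$
|\BE e^{itS}|\le\prod_{j\in J}\BE|\phi_j(t)|\le\exp\Big(-\frac12\sum_{j\in J}\BE(1-\cos tZ_j)\Big),
$$
and Lemma \ref{lem:conc} a) and b) give the claim.

Next we fix the value of $Y'$. Consider the events $\{X_i(Y')\ne0\}$ and $\{\BP(Z_j\ne0\mid Y')>Kp\}$. Their probabilities are at most $p$ and $2D/K$, and at most $2D^4$ of them involve coordinates in any given $N_j$. For $K$ large in terms of $D$, the local lemma applies with $k=2D^4$. It provides a value $y'$ such that
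$$
g(y')=0,\qquad\max_j\BP(Z_j\ne0\mid Y'=y')\le Kp,\qquad\sum_j\BE[\varphi_r(Z_j)\mid Y'=y']\le ep^{-2}.
$$
With $Y'$ replaced by $y'$, the variables $Z_j$ sum to $S$ and have a dependency graph with degrees less than $D^4$. Proposition \ref{prop:clump}, applied to these variables, completes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{$U$-statistics of Poisson processes with real kernels}

Let $\zeta$ be a Poisson process with a $\sigma$-finite diffuse intensity measure $L$ on a Borel space. Let $\ell\ge2$, and let $h$ be a symmetric measurable real function of $\ell$ variables with $L^\ell(h\ne0)<\infty$. Define
$$
S=\frac1{\ell!}\sum_{(x_1,\dots,x_\ell)\in\zeta^\ell_{\ne}}h(x_1,\dots,x_\ell),\qquad
\nu(B)=\frac1{\ell!}L^\ell(h\in B\setminus\{0\}),
$$
and
$$
\varrho=\max_{1\le i<\ell}\ \sup_{x_1,\dots,x_i}L^{\ell-i}\big(h(x_1,\dots,x_i,\cdot)\ne0\big).
$$

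\begin{theorem}\label{thm:U}
We have $d_K(S,P_\nu)\le C2^\ell\varrho$.
\end{theorem}

Kernels with values in $\{0,1\}$ are treated, with magic factors, in \cite[Subsection 3.2]{PS}. For real kernels, \cite[Section 7]{DST} gives a bound in total variation that grows with $\nu(\R)$. For the weighted geometric graph of the introduction we have $\varrho\le tk_d\delta^d$, which proves \eqref{eq:example}.

\begin{proof}[Proof of Theorem \ref{thm:U}]
Let $\xi$ be the point process of the $\ell$-element subsets of $\zeta$ on which $h\ne0$, so that $S=\xi(h)$. By the multivariate Mecke formula, a reduced Palm version at $x=\{x_1,\dots,x_\ell\}$ consists of the subsets of $\zeta\cup x$ with this property, other than $x$ itself. Hence $\xi^x\ge\xi$, and $\xi^x-\xi$ consists of those subsets that meet $x$. By the same formula, $\Gamma$ is the intensity measure of the ordered pairs of distinct intersecting elements of $\xi$. In particular it is symmetric. Finally,
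$$
\BE(\xi^x-\xi)(\BX)\le\sum_{i=1}^{\ell-1}\binom\ell i\frac{\varrho}{(\ell-i)!}\le2^\ell\varrho,
$$
so Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Determinantal point processes}

Theorem \ref{thm:main} does not require the dependence to be local. Let $\xi$ be a determinantal point process on a closed cube in $\R^d$ with a continuous Hermitian kernel $K$. Let $\eta$ be a Poisson process with intensity measure $K(x,x)\,dx$.

\begin{theorem}
If the eigenvalues of $K$ lie in $[0,\eps]$ with $\eps<1$, then $d_K(\xi(f),\eta(f))\le C\eps$ for every measurable $f$.
\end{theorem}

In particular, an independent thinning of such a process with retention probability $p$ satisfies this bound with $\eps=p$, however large the cube is.

\begin{proof}
By a theorem of Goldman \cite{Goldman}, see also \cite{MO}, the reduced Palm versions can be chosen so that $\xi^x\le\xi$. Then $\BE|\xi^x-\xi|$ is the difference of the two intensity measures, and $\Gamma(dx,dy)=|K(x,y)|^2\,dx\,dy$. This measure is symmetric, and Mercer's expansion gives $\int|K(x,y)|^2dy\le\eps K(x,x)$. So \eqref{eq:hyp} holds.
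\end{proof}

\subsection{Vacancy and isolated points in the Boolean model}

Let $\eta_t$ be a stationary Poisson process of intensity $t$ in $\R^d$, and let $W$ be a bounded Borel set. For $v>0$ let $V$ be the volume of the part of $W$ that is not covered by the balls of radius $v$ around the points of $\eta_t$. Let $N$ be the number of points of $\eta_t\cap W$ that have no other point within distance $v$.

Divide a large box containing $W$ into cubes $Q_z=vz+[0,v)^d$, $z\in\Z^d$, and write $V$ and $N$ as the sums of the contributions of these cubes. In both cases, joining $z$ and $z'$ when $\|z-z'\|_\infty\le2$ gives a dependency graph. Let $\nu_V$ and $\nu_N$ be the measures \eqref{eq:clump}.

\begin{theorem}\label{thm:boolean}
If $s=tk_dv^d\ge1$, then
$$
d_K(V,P_{\nu_V})\le C_d\,s^de^{-s}\qquad\text{and}\qquad d_K(N,P_{\nu_N})\le C_d\,se^{-s},
$$
where $C_d$ depends only on $d$.
\end{theorem}

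Limit theorems for the vacancy are classical \cite{Hall}. The limit is compound Poisson or normal, depending on how $s$ grows with the size of $W$. Theorem \ref{thm:boolean} needs no relation between the two, so one bound covers both regimes and the transition between them.

\begin{proof}
The expected contribution of a cube to $N$ is at most $tv^de^{-s}=se^{-s}/k_d$. For $V$, choose at most $C_ds^d$ points such that every point of $Q_z$ is within distance $v/s$ of one of them. If $Q_z$ is not covered, one of these points is the centre of an empty ball of radius $v(1-1/s)$. Each such ball is empty with probability $e^{-s(1-1/s)^d}\le e^{d-s}$. Now apply Theorem \ref{thm:clump} with $D=5^d$.
\end{proof}

\subsection{Maximal inradii of Poisson-Voronoi tessellations}

Let $W$ be a bounded Borel set of volume $1$. The inradius of the Voronoi cell of $x\in\eta_t$, measured from $x$, is half the distance from $x$ to its nearest neighbour. So
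$$
T_t=\max_{x\in\eta_t\cap W}\ \min_{y\in\eta_t\setminus\{x\}}tk_d\|x-y\|^d-\log t
$$
is a transform of the maximal inradius. Let $Y$ satisfy $\BP(Y\le u)=\exp(-e^{-u})$, and put
$$
\beta_d=\frac{k_{d-1}}{k_d}\int_0^1\Big(1-\frac{\rho^2}4\Big)^{(d-1)/2}d\rho,\qquad
\alpha_d=\frac{dk_d}{2k_{d-1}}\Big(\frac43\Big)^{(d-1)/2}.
$$

\begin{theorem}\label{thm:inradius}
We have
$$
\lim_{t\to\infty}t^{\beta_d}\,d_K(T_t,Y)=\alpha_d\Big(\frac{1+\beta_d}e\Big)^{1+\beta_d}.
$$
\end{theorem}

The convergence of $T_t$ to $Y$ was shown in \cite{CC}, and the bound $O(\log(t)/\sqrt t)$ in \cite[Subsection 3.6]{PS}. The number $\beta_d$ is the proportion of a unit ball that lies outside a second unit ball with centre at distance $1$. Thus $1/2<\beta_d<1$ for $d\ge2$, and the true rate is faster by a power of $t$. For example, $\beta_2=\frac13+\frac{\sqrt3}{2\pi}$ and $\beta_3=\frac{11}{16}$.

\begin{proof}[Proof of Theorem \ref{thm:inradius}]
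Until the last paragraph, let $u\in[-\log\log t,\log t]$; all estimates are uniform in this range. Put $s=u+\log t$ and define $v$ by $s=tk_dv^d$. Then $s\to\infty$ and $v\to0$. We have $\{T_t\le u\}=\{N=0\}$ and $\BE N=e^{-u}$. If $\kappa$ is the expected number of clumps, Theorem \ref{thm:boolean} gives
\begin{equation}\label{eq:void}
\BP(T_t\le u)=e^{-\kappa}+O(\log^2(t)/t).
\end{equation}

Call the points counted by $N$ isolated. For $R\ge2$ let $N_2(R)$ be the number of unordered pairs of isolated points at distance at most $Rv$. Let $N_3$ be the number of triples of isolated points with diameter at most $4v$. Then
\begin{equation}\label{eq:sandwich}
\BE N_2(2)-3\,\BE N_3\le e^{-u}-\kappa\le\BE N_2(9\sqrt d).
\end{equation}
For the upper bound, connect the points of each clump by a tree with edges of length at most $9\sqrt d\,v$. For the lower bound, note that the pairs counted by $N_2(2)$ that belong to no triple counted by $N_3$ are disjoint, and that each of them lies in one clump.

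Let $b(\rho)$ be the proportion of a unit ball that lies outside a unit ball with centre at distance $\rho$. Then $b(1)=\beta_d$ and $b'(1)=d/(2\alpha_d)$. The volume of $W\cap(W-y)$ tends to $1$ as $y\to0$. So the Mecke formula and Laplace's method give, for fixed $R\ge2$,
$$
\BE N_2(R)\sim\frac{ds}2\,e^{-u}\int_1^R\rho^{d-1}e^{-sb(\rho)}\,d\rho\sim\alpha_de^{-u}e^{-\beta_ds}.
$$
Now let $x_1,x_2,x_3$ have pairwise distances greater than $v$, and suppose that the smallest angle of their triangle is at $x_3$. The points $x_3+y$ with $\|y\|\le v$ and $\langle y,x_3-x_i\rangle\ge0$ for $i=1,2$ fill at least a third of the ball of radius $v$ around $x_3$. They lie outside the balls of radius $v$ around $x_1$ and $x_2$. Consequently,
$$
\BE N_3\le C_d\,e^{-u}s^2e^{-(\beta_d+1/3)s}.
$$
By \eqref{eq:sandwich}, $e^{-u}-\kappa\sim\alpha_dt^{-\beta_d}e^{-(1+\beta_d)u}$, which tends to $0$. Inserting this into \eqref{eq:void}, we find
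$$
t^{\beta_d}\big(\BP(T_t\le u)-\BP(Y\le u)\big)=\alpha_de^{-(1+\beta_d)u}\exp(-e^{-u})+o(1).
$$

At the two ends of our range the right-hand side tends to $0$, and $\BP(Y\le u)$ is within $1/t$ of $0$ or $1$. By monotonicity, the two distribution functions differ by $o(t^{-\beta_d})$ outside the range. It remains to note that $x^{1+\beta_d}e^{-x}$ attains its maximum at $x=1+\beta_d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aldous} D.~Aldous. \emph{Probability approximations via the Poisson clumping heuristic}. Springer, New York, 1989.

\bibitem{Arak} T.~V. Arak. On the convergence rate in Kolmogorov's uniform limit theorem.~I. \emph{Theory Probab. Appl.}, 26:219--239, 1981.

\bibitem{AZ} T.~V. Arak and A.~Yu. Zaitsev. Uniform limit theorems for sums of independent random variables. \emph{Proc. Steklov Inst. Math.}, 174, 1988.

\bibitem{AGG} R.~Arratia, L.~Goldstein, and L.~Gordon. Two moments suffice for Poisson approximations: the Chen-Stein method. \emph{Ann. Probab.}, 17:9--25, 1989.

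\bibitem{Barbour} A.~D. Barbour. Stein's method and Poisson process convergence. \emph{J. Appl. Probab.}, 25A:175--184, 1988.

\bibitem{BB} A.~D. Barbour and T.~C. Brown. Stein's method and point process approximation. \emph{Stochastic Process. Appl.}, 43:9--31, 1992.

\bibitem{BCX} A.~D. Barbour, V.~\v{C}ekanavi\v{c}ius, and A.~Xia. On Stein's method and perturbations. \emph{ALEA}, 3:31--53, 2007.

\bibitem{BCL} A.~D. Barbour, L.~H.~Y. Chen, and W.-L. Loh. Compound Poisson approximation for nonnegative random variables via Stein's method. \emph{Ann. Probab.}, 20:1843--1866, 1992.

\bibitem{BC} A.~D. Barbour and O.~Chryssaphinou. Compound Poisson approximation: a user's guide. \emph{Ann. Appl. Probab.}, 11:964--1002, 2001.

\bibitem{BHJ} A.~D. Barbour, L.~Holst, and S.~Janson. \emph{Poisson approximation}. Oxford University Press, 1992.

\bibitem{BU98} A.~D. Barbour and S.~Utev. Solving the Stein equation in compound Poisson approximation. \emph{Adv. in Appl. Probab.}, 30:449--475, 1998.

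\bibitem{BU99} A.~D. Barbour and S.~Utev. Compound Poisson approximation in total variation. \emph{Stochastic Process. Appl.}, 82:89--125, 1999.

\bibitem{BX99} A.~D. Barbour and A.~Xia. Poisson perturbations. \emph{ESAIM Probab. Statist.}, 3:131--150, 1999.

\bibitem{BX00} A.~D. Barbour and A.~Xia. Estimating Stein's constants for compound Poisson approximation. \emph{Bernoulli}, 6:581--590, 2000.

\bibitem{Boas} R.~P. Boas. \emph{Entire functions}. Academic Press, New York, 1954.

\bibitem{CC} P.~Calka and N.~Chenavier. Extreme values for characteristic radii of a Poisson-Voronoi tessellation. \emph{Extremes}, 17:359--385, 2014.

\bibitem{CN} V.~\v{C}ekanavi\v{c}ius and S.~Y. Novak. Compound Poisson approximation. \emph{Probab. Surv.}, 19:271--350, 2022.

\bibitem{Daly} F.~Daly. On magic factors in Stein's method for compound Poisson approximation. \emph{Electron. Commun. Probab.}, 22, 2017.

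\bibitem{DST} L.~Decreusefond, M.~Schulte, and C.~Th\"ale. Functional Poisson approximation in Kantorovich-Rubinstein distance with applications to U-statistics and stochastic geometry. \emph{Ann. Probab.}, 44:2147--2197, 2016.

\bibitem{Goldman} A.~Goldman. The Palm measure and the Voronoi tessellation for the Ginibre process. \emph{Ann. Appl. Probab.}, 20:90--128, 2010.

\bibitem{HSS} B.~Haeupler, B.~Saha, and A.~Srinivasan. New constructive aspects of the Lov\'asz local lemma. \emph{J. ACM}, 58(6), Art.~28, 2011.

\bibitem{Hall} P.~Hall. \emph{Introduction to the theory of coverage processes}. Wiley, New York, 1988.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson process}. Cambridge University Press, 2018.

\bibitem{MO} J.~M{\o}ller and E.~O'Reilly. Couplings for determinantal point processes and their reduced Palm distributions with a view to quantifying repulsiveness. \emph{J. Appl. Probab.}, 58:469--483, 2021.

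\bibitem{PS} F.~Pianoforte and M.~Schulte. Poisson approximation with applications to stochastic geometry. \emph{Electron. J. Probab.}, 26, 2021.

\bibitem{Ross} N.~Ross. Fundamentals of Stein's method. \emph{Probab. Surv.}, 8:210--293, 2011.

\bibitem{Zaitsev} A.~Yu. Zaitsev. On the accuracy of approximation of distributions of sums of independent random variables, which are nonzero with a small probability, by means of accompanying laws. \emph{Theory Probab. Appl.}, 28:657--669, 1984.

\end{thebibliography}

\end{document}
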